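\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CZ}{\mu_{\mathrm{CZ}}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\title[Dynamical convexity in the spatial restricted three-body problem]{A trace criterion and dynamical convexity in the spatial restricted three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an index criterion for mechanical systems in $\R^3$ with a constant magnetic field and Newtonian singularities. If the speed, regarded as a function on the Hill region, is strictly superharmonic, then every periodic orbit has Conley-Zehnder index at least $2$. Degenerate orbits and collision orbits are included. The hypothesis is the trace of the matrix inequality used by Liu and Salom\~ao to detect convex energy surfaces in two degrees of freedom.

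We use the criterion to show that the spatial circular restricted three-body problem is dynamically convex around both primaries, for every mass ratio and every energy below the first Lagrange value. The index bound is sharp, persists slightly above that value, and also holds in the spatial Hill problem below its critical value. A variant of the argument shows that the subcritical planar problem is weakly convex for every mass ratio.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Dynamical convexity is a lower bound on the Conley-Zehnder indices of periodic orbits. It was introduced by Hofer, Wysocki, and Zehnder \cite{HWZ} for the three-sphere and extended to general contact manifolds by Abreu and Macarini \cite{AM1}. Many theorems on Reeb flows assume it, but it is hard to verify in a given system, since it concerns all periodic orbits at once.

In the planar restricted three-body problem, the usual way to verify it is to show that a double cover of the regularized energy surface is a convex three-sphere. Liu and Salom\~ao \cite{LS1} reduced this convexity to the positivity of a $2\times 2$ matrix over the Hill region. For equal masses, they checked the positivity at the critical energy and carried it to lower energies by monotonicity. They treated orbits near the first Lagrange point by a separate index estimate.

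In the spatial problem, the regularized energy surface around a primary is $S^2\times S^3$, so no cover of it is a convex hypersurface. We prove that it is nevertheless dynamically convex, for all masses and all subcritical energies. We follow the scheme of \cite{LS1}, but use only the trace of the matrix. The new point is that in dimension three a positive trace already forces two negative directions for the second variation of the action. Since Newtonian potentials are harmonic, the trace contains no second derivatives of the gravitational potential, and its sign can be determined by hand.

\subsection{The setting}

Fix $b\in\R^3$ and points $o_1,\ldots,o_l\in\R^3$, called centers. Consider the Hamiltonian
\begin{equation}\label{eq:H}
H(p,q)=\frac12|p+b\times q|^2+U(q),
\end{equation}
where $U$ is smooth away from the centers and $U+m_i/|q-o_i|$ is smooth near $o_i$, for some $m_i>0$. The equations of motion are
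\begin{equation}\label{eq:motion}
\dot q=p+b\times q,\qquad \ddot q=2b\times\dot q-\nabla U(q).
\end{equation}
The Hill region at energy $E$ is $\mathcal H_E:=\{U\leq E\}\cup\{o_1,\ldots,o_l\}$, and the speed on it is $r:=\sqrt{2(E-U)}$.

Let $\dot\Sigma_E$ be the set of regular points of $H^{-1}(E)$. Moser's regularization \cite{Moser}, see also \cite{CJK,MvK}, completes $\dot\Sigma_E$ to a smooth five-manifold $\Sigma_E$ by adding a two-sphere of collisions over each center. The restriction $\omega$ of $\sum dp_i\wedge dq_i$ extends to $\Sigma_E$ with one-dimensional kernel. After multiplication by a positive function equal to $|q-o_i|$ near $o_i$, the Hamiltonian vector field extends to a nowhere vanishing section of this kernel.

By a \emph{periodic orbit} we mean a closed orbit $P$ of this regularized flow. It may be degenerate, multiply covered, or pass through collisions. We denote by $T(P)$ its period in the original time of \eqref{eq:motion}, and by $\CZ(P)$ its lower semicontinuous transverse Conley-Zehnder index, see Section \ref{sec:CZ}.

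\begin{defi}
The trace condition holds at energy $E$ on an open set $\mathcal O\subset\R^3$ if
\begin{equation}\label{eq:trace}
\mathcal K_E:=2(E-U)\Delta U+|\nabla U|^2>0
\end{equation}
at every point of $\mathcal O\cap\mathcal H_E$ other than the centers.
\end{defi}

For a linear magnetic potential, the matrix in \cite[Theorem 9.1]{LS1} is $r\nabla^2U+r^{-1}\nabla U\otimes\nabla U$. This expression makes sense in any dimension, and $\mathcal K_E$ is $r$ times its trace. Equivalently, $\mathcal K_E=-r^3\Delta r$ where $r>0$.

\subsection{The main abstract result}

\begin{thm}\label{thm:abstract}
Let $P\subset\Sigma_E$ be a periodic orbit of \eqref{eq:H}. If the trace condition holds on an open set containing the projection of $P$ to the $q$-space, then $\CZ(P)\geq2$.
\end{thm}

The proof tests the second variation on the seven-dimensional space of infinitesimal similarities of $\R^3$. Every hyperplane in this space contains four vector fields that together weigh all directions equally at every point. When the second variation is summed over these fields, the Hessian of $U$ is replaced by its trace, and the remaining terms not appearing in \eqref{eq:trace} form a total derivative. Hence the second variation takes a negative value on every hyperplane.

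\subsection{The main application}

Let $e_1,e_2,e_3$ be the standard basis and let $0<\mu<1$. The spatial circular restricted three-body problem is \eqref{eq:H} with $b=e_3$ and
\begin{equation}\label{eq:U}
U(q)=-\frac{1-\mu}{|q+\mu e_1|}-\frac{\mu}{|q-(1-\mu)e_1|}-\frac12(q_1^2+q_2^2).
\end{equation}
The centers $-\mu e_1$ and $(1-\mu)e_1$ are the earth and the moon. The first Lagrange point $l_1$ is the equilibrium whose position $\hat l_1$ lies between them, and its energy is $L_1(\mu)$.

Let $\M_{\mu,E}\subset\Sigma_E$ be the part lying over the components of $\mathcal H_E$ that contain a primary. For $E<L_1(\mu)$, it has two components $\M^e_{\mu,E}$ and $\M^m_{\mu,E}$. By Cho, Jung, and Kim \cite{CJK}, the flow on each of them is a reparametrized Reeb flow on the unit cotangent bundle $S^*S^3$ with its standard contact structure. The lowest degree in which the contact homology of $S^*S^3$ is non-zero is $2$. Accordingly, such a flow is \emph{dynamically convex} if all its periodic orbits have index at least $2$, see \cite{AM1,AM2}.

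The spatial Hill problem is \eqref{eq:H} with $b=e_3$ and $U=-3/|q|-\frac32q_1^2+\frac12q_3^2$. Its critical value is $-9/2$.

\begin{thm}\label{thm:main}
For every $0<\mu<1$, the following statements hold:
\begin{itemize}
\item[(i)] For every $E<L_1(\mu)$, both $\M^e_{\mu,E}$ and $\M^m_{\mu,E}$ are dynamically convex.
\item[(ii)] There exists $\epsilon=\epsilon(\mu)>0$ such that $\CZ(P)\geq2$ for every periodic orbit $P\subset\M_{\mu,E}$ with $L_1(\mu)\leq E<L_1(\mu)+\epsilon$.
\item[(iii)] For every $E\leq L_1(\mu)$, each periodic orbit $P\subset\M_{\mu,E}$ satisfies $\CZ(P)\geq\lfloor T(P)/14\rfloor$.
\end{itemize}
The index bounds in (i) and (iii) also hold on the bounded component of the spatial Hill problem for every $E<-9/2$.
\end{thm}

The bound $2$ is optimal. At subcritical energies, the retrograde circular orbit of the spatial rotating Kepler problem is nondegenerate and has index $2$, see \cite{Lee}, and it persists for small $\mu$. Item (iii) bounds the period in terms of the index, uniformly in the mass ratio and up to the critical energy.

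\subsection{Weak convexity in the planar problem}

The planar problem is the subsystem $q_3=p_3=0$. Below $L_1(\mu)$, its bounded regularized components are copies of $\R P^3$. Such a component is \emph{weakly convex} if the index of every contractible periodic orbit, computed within the planar problem, is at least $2$. It is dynamically convex if these indices are at least $3$.

\begin{thm}\label{thm:planar}
For every $0<\mu<1$ and every $E<L_1(\mu)$, both bounded regularized components of the planar circular restricted three-body problem are weakly convex.
\end{thm}

We do not exclude contractible planar orbits of index $2$. In particular, Theorem \ref{thm:main} does not imply dynamical convexity of the planar problem.

\subsection{Related works}

Contact type up to slightly above $L_1(\mu)$ was proved in \cite{AFKP} for the planar problem and in \cite{CJK} for the spatial problem. Planar dynamical convexity was obtained for the rotating Kepler problem in \cite{AFFK}, around a sufficiently light primary in \cite{AFFHK}, and with computer assistance on a range of subcritical parameters in \cite{JvK}. The following results reach the critical value.

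\begin{thm}[Liu--Salom\~ao \cite{LS1,LS2,LS3}]
The bounded components of the planar restricted three-body problem are dynamically convex for all $E<L_1(\mu)$ if $\mu$ is sufficiently close to $1/2$ or to $0$. The same is true for the planar Hill problem below its critical value.
\end{thm}

The convexity criterion in \cite{LS1} extends that of Salom\~ao \cite{Sa} for mechanical systems.

Less is known in three degrees of freedom. Moreno and van Koert \cite{MvK} constructed global hypersurfaces of section. Lee \cite{Lee} computed the indices in the integrable case $\mu=0$, and Aydin \cite{Aydin} determined them, partly numerically, along several families in the spatial Hill problem. We know of no earlier proof of spatial dynamical convexity up to $L_1(\mu)$ for any $0<\mu<1$. Theorem \ref{thm:main}-(i) verifies the index hypothesis of the multiplicity theorems in \cite{AM2}.

Several ideas in our proofs have classical sources. Summing a second variation over conformal vector fields goes back to Lawson and Simons \cite{LaSi}. Choosing a center to meet orthogonality conditions is the method of Hersch \cite{Hersch} and Reilly \cite{Reilly}. The closest analogue of Theorem \ref{thm:abstract}, and the one that suggested it, is the theorem of Harrell and Loss \cite{HL} that the operator $-d^2/ds^2-\kappa^2$ on a closed plane curve with curvature $\kappa$ has two non-positive eigenvalues. Theorem \ref{thm:main}-(iii) is an estimate of Bonnet-Myers type; see \cite{BT,Assenza} for Ricci curvature in magnetic systems. The comparison with the axis through the primaries in Section \ref{sec:3bp} is of the kind used in \cite{AFKP,CJK}.

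\section{Preliminaries}

\subsection{The Conley-Zehnder index}\label{sec:CZ}

For a path $\Psi:[0,T]\to\mathrm{Sp}(2n)$ with $\Psi(0)=I$, let $\CZ(\Psi)$ be the smallest index of nondegenerate paths arbitrarily close to $\Psi$. The sign is chosen so that a short path generated by a positive definite quadratic Hamiltonian has index $n$. This index is invariant under conjugation and additive under direct sums. The largest index of nearby nondegenerate paths is
\begin{equation}\label{eq:upper}
\CZ^+(\Psi)=\CZ(\Psi)+\dim\ker(\Psi(T)-I),
\end{equation}
see \cite[Theorem 6.1.8]{Long}. The function $\CZ^+$ is upper semicontinuous, and equals $1$ on the constant path in $\mathrm{Sp}(2)$.

Consider the symplectic bundle $\Xi:=T\Sigma_E/\ker\omega$. Over $\dot\Sigma_E$ we have a symplectic splitting
\begin{equation}\label{eq:split}
T\R^6\cong\mathrm{span}(X_H,Y)\oplus\Xi,\qquad Y:=\nabla H/|\nabla H|^2.
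\end{equation}
Along a loop in $\dot\Sigma_E$, we trivialize $\Xi$ so that the resulting frame of $T\R^6$ is homotopic to a constant one. The collision spheres have codimension $3$, so loops and homotopies of loops can be pushed off them. We thus obtain a homotopy class of trivializations along every loop in $\Sigma_E$, compatible with homotopies of loops. Along a contractible loop, it is the class that extends over a capping disk. The index $\CZ(P)$ is that of the linearized flow on $\Xi$ in this trivialization. The same convention applies to any regular energy surface in $\R^{2n}$.

\subsection{The second variation}

Let $K(p,q)$ be a smooth Hamiltonian on an open subset of $\R^{2n}$ with $\partial_p^2K>0$, and let $P$ be a non-constant $T$-periodic orbit of $K$. For $\xi\in W^{1,2}(\R/T\Z,\R^n)$ and $\tau\in L^2(\R/T\Z,\R)$, define
$$
\mathcal Q(\xi,\tau):=\max_{\eta\in\R^n}\big\{2\eta\cdot\dot\xi-d^2K(\zeta,\zeta)-2\tau\,dK(\zeta)\big\},\qquad
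Q(\xi,\tau):=\int_0^T\mathcal Q(\xi,\tau)\,dt.
$$
Here $\zeta:=(\eta,\xi)$, and the derivatives of $K$ are evaluated along $P$. The quadratic form $Q$ is the second variation of the Lagrangian action at fixed energy, where $\tau$ is the variation of the time parametrization.

If $K=\frac12|p+F(q)|^2+V(q)$, then the substitution $\eta'=\eta+DF\,\xi$ gives
$$
dK(\zeta)=\dot q\cdot\eta'+\nabla V\cdot\xi,\qquad d^2K(\zeta,\zeta)=|\eta'|^2+\dot q\cdot D^2F(\xi,\xi)+\nabla^2V(\xi,\xi).
$$
Maximizing over $\eta'$, we find
\begin{equation}\label{eq:QF}
\mathcal Q=|\dot\xi-\tau\dot q|^2-2(DF\,\xi)\cdot\dot\xi-\dot q\cdot D^2F(\xi,\xi)-\nabla^2V(\xi,\xi)-2\tau\nabla V\cdot\xi.
\end{equation}
For the Hamiltonian \eqref{eq:H}, this reads
\begin{equation}\label{eq:Q}
\mathcal Q=|\dot\xi-\tau\dot q|^2-2b\cdot(\xi\times\dot\xi)-\nabla^2U(\xi,\xi)-2\tau\nabla U\cdot\xi.
\end{equation}

We use the Morse index theorem for periodic boundary conditions.

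\begin{thm}[Duistermaat \cite{Du}, Long {\cite[Theorem 7.3.1]{Long}}]\label{thm:morse}
Let $\Psi:[0,T]\to\mathrm{Sp}(2n)$ be the linearized flow of $K$ along $P$, in the standard frame. Then the Morse index of $\xi\mapsto Q(\xi,0)$ on $W^{1,2}(\R/T\Z,\R^n)$ equals $\CZ(\Psi)$.
\end{thm}

The next statement is a form of the known relation between the free-period Morse index and the transverse index, compare \cite{MP}. We include a proof.

\begin{prop}\label{prop:index}
Assume that $P$ is nondegenerate in its energy surface. If $Q$ is negative definite on a $k$-dimensional space of pairs $(\xi,\tau)$, then $\CZ(P)\geq k$.
\end{prop}

\begin{proof}
Let $E$ be the energy of $P$, and let $K_N:=K+\frac N2(K-E)^2$ with $N>0$. The flows of $K$ and $K_N$ agree on $K^{-1}(E)$, and $d^2K_N=d^2K+N\,dK\otimes dK$ along $P$. Let $Q_N$ be the second variation of $K_N$. Since $-Na^2\leq-2\tau a+\tau^2/N$ for all $a\in\R$, we have
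$$
Q_N(\xi,0)\leq Q(\xi,\tau)+\frac1N\int_0^T\tau^2dt.
$$
For $N$ large, the right-hand side is negative definite on the given space. Hence $(\xi,\tau)\mapsto\xi$ is injective on that space, and Theorem \ref{thm:morse} gives $\CZ(\Psi)\geq k$ for the linearized flow $\Psi$ of $K_N$.

Let $\Phi$ be the transverse linearized flow. The path $\Psi$ preserves $X=X_K$ and $dK$. In the frame \eqref{eq:split}, it therefore has the form
$$
X\mapsto X,\qquad u\mapsto\Phi u+a(u)X\quad(u\in\Xi),\qquad Y\mapsto Y+u_0+cX,
$$
with time-dependent $a,u_0,c$. Conjugation by $(X,Y)\mapsto(\delta X,Y/\delta)$ multiplies $a,u_0,c$ by $\delta,\delta,\delta^2$. Thus $\Psi$ is conjugate to paths arbitrarily close to $I_2\oplus\Phi$. Since $\Psi(T)X=X$ and $\Phi$ is nondegenerate, \eqref{eq:upper} gives
$$
k+1\leq\CZ(\Psi)+1\leq\CZ^+(\Psi)\leq\CZ^+(I_2\oplus\Phi)=1+\CZ(P).
$$
\end{proof}

\subsection{Removing degeneracies and collisions}

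\begin{prop}\label{prop:approx}
Let $P\subset\Sigma_E$ be a periodic orbit, let $z_0\in P\cap\dot\Sigma_E$, and let $\mathcal B\subset\R^6$ be a small ball around $z_0$. There exist functions $\phi_n$ supported in $\mathcal B$, with $\phi_n\to0$ in $C^\infty$, and periodic orbits $P_n$ of $H+\phi_n$ with energy $E$, such that:
\begin{itemize}
\item[(i)] $P_n$ is nondegenerate and has no collisions.
\item[(ii)] $P_n\to P$ smoothly in the regularized time. In particular, $T(P_n)\to T(P)$.
\item[(iii)] $\CZ(P_n)=\CZ(P)$.
\end{itemize}
The same holds for a non-constant periodic orbit of any smooth Hamiltonian on an open subset of $\R^{4}$.
\end{prop}

\begin{proof}
Take a Hamiltonian flow box in $\mathcal B$, that is, symplectic coordinates $(t,e,u)\in\R\times\R\times\R^4$ centered at $z_0$ with $H=E+e$ and $X_H=\partial_t$. We may assume that $P$ meets the box only along $\{e=0,u=0\}$. For small $\delta>0$, following the simple orbit underlying $P$ defines a smooth map $\Pi$ from $\{t=\delta,e=0\}$ to $\{t=-\delta,e=0\}$ near $u=0$, with $\Pi(0)=0$.

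Let $\beta\geq0$ be supported in $(-\delta,\delta)$ with integral $1$, and let $\chi(e,u)$ be a cutoff function equal to $1$ near the origin. For small $\varepsilon>0$ and $\ell\in\R^4$, set
$$
\phi:=\beta(t)\chi(e,u)\Big(-\frac\varepsilon2|u|^2+\ell\cdot u\Big).
$$
In the box, $\{H+\phi=E\}$ is a graph over $(t,u)$, which identifies its regularization with $\Sigma_E$. Near $P$ the equations are $\dot t=1$ and $\dot u=\beta(t)J(-\varepsilon u+\ell)$, where $J$ is the standard complex structure. Crossing the box is thus the affine map
$$
u\mapsto e^{-\varepsilon J}u+C_\varepsilon\ell,\qquad C_\varepsilon:=\int_0^1e^{-\varepsilon sJ}J\,ds,
$$
and $C_\varepsilon$ is invertible.

First take $\ell=0$. Then $P$ is still periodic, and its transverse linearized equation $\dot u=JSu$ becomes $\dot u=J(S-\varepsilon\beta I)u$. A non-zero solution of a linear equation vanishes nowhere. Hence the crossing form $-\int\beta|u|^2dt$ with respect to the parameter $\varepsilon$ is negative definite on the periodic solutions at $\varepsilon=0$. It follows, see \cite{RS}, that for small $\varepsilon>0$ the orbit is nondegenerate and has the smallest nearby index, which is $\CZ(P)$.

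Fix such an $\varepsilon$. The collision spheres have dimension $2$. So the points of the four-dimensional section $\{t=\delta,e=0\}$ that collide before returning form a null set. Choose a small $u_*$ outside this set, and define $\ell$ by
$$
e^{-\varepsilon J}\Pi(u_*)+C_\varepsilon\ell=u_*.
$$
The orbit through $u_*$ is then periodic and has no collisions. Traverse it with the multiplicity of $P$. As $u_*\to0$, we have $\ell\to0$ and this orbit converges to $P$. Hence it is nondegenerate with index $\CZ(P)$ for small $u_*$. Letting $\varepsilon\to0$, with $u_*$ sufficiently small for each $\varepsilon$, gives the sequence. For a smooth Hamiltonian, the step with $\ell=0$ suffices.
\end{proof}

We always parametrize $P_n$ so that $P_n(0)\to z_0$, and we write $Q_n$ for the second variation of $H+\phi_n$ along $P_n$. Since $\partial_p^2(H+\phi_n)>0$ for $n$ large, Proposition \ref{prop:index} applies to $P_n$.

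\section{Proof of Theorem \ref{thm:abstract}}

\subsection{Infinitesimal similarities}

Let $\mathcal V$ be the space of vector fields
$$
\xi(q)=\lambda q+w\times q+a,\qquad(\lambda,w,a)\in\R\times\R^3\times\R^3.
$$
To each $\sigma=(\lambda,c,s)\in\R\times\R^3\times\R$ we associate four elements of $\mathcal V$. Writing $x:=\lambda q-c$, they are
$$
\xi_0^\sigma:=x,\qquad\xi_j^\sigma:=e_j\times x+se_j,\quad j=1,2,3.
$$
These are the imaginary parts of the products of the quaternions $1,i,j,k$ with $s+x$.

\begin{lem}\label{lem:frames}
The following statements hold:
\begin{itemize}
\item[(i)] $\sum_{j=0}^3\xi_j^\sigma\otimes\xi_j^\sigma=(|x|^2+s^2)I$.
\item[(ii)] Let $B$ be a quadratic form on $\mathcal V$ with $\sum_{j=0}^3B(\xi_j^\sigma)<0$ for every unit vector $\sigma\in\R^5$. Then $B$ is negative definite on a two-dimensional subspace.
\end{itemize}
\end{lem}

\begin{proof}
For $y\in\R^3$, we have
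$$
\sum_{j=0}^3(\xi_j^\sigma\cdot y)^2=(x\cdot y)^2+|x\times y+sy|^2=(|x|^2+s^2)|y|^2,
$$
which is (i). If the conclusion of (ii) fails, then $B\geq0$ on the kernel of some linear functional $\ell$ on $\mathcal V$. The conditions $\ell(\xi_j^\sigma)=0$, $j=0,\ldots,3$, are four homogeneous linear equations in $\sigma\in\R^5$. They have a unit solution, for which $\sum_jB(\xi_j^\sigma)\geq0$. This contradicts the hypothesis.
\end{proof}

\subsection{The trace identity}

Fix a smooth function $\theta(q)$. For $\xi=\lambda q+w\times q+a$, define
\begin{equation}\label{eq:tau}
\tau_\xi:=\lambda+\theta\,\nabla U\cdot\xi,\qquad\kappa:=\Delta U+(2\theta-\theta^2r^2)|\nabla U|^2.
\end{equation}
Observe that $\tau_\xi$ is linear in $\xi$.

\begin{prop}\label{prop:identity}
Along any collision-free solution of \eqref{eq:motion} with energy $E$, and for every $\sigma\in\R^5$,
\begin{equation}\label{eq:identity}
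\sum_{j=0}^3\mathcal Q(\xi_j^\sigma,\tau_{\xi_j^\sigma})=\frac d{dt}\big(2x\cdot\dot x+4s\,b\cdot x\big)-(|x|^2+s^2)\kappa.
\end{equation}
\end{prop}

\begin{proof}
For $\xi\in\mathcal V$ we have $\dot\xi-\tau_\xi\dot q=w\times\dot q-\theta(\nabla U\cdot\xi)\dot q$, and the two summands are orthogonal. Since $|\dot q|=r$, formula \eqref{eq:Q} becomes
\begin{align*}
\mathcal Q(\xi,\tau_\xi)={}&|w\times\dot q|^2-2\lambda\nabla U\cdot\xi-2b\cdot(\xi\times\dot\xi)\\
&-\nabla^2U(\xi,\xi)-(2\theta-\theta^2r^2)(\nabla U\cdot\xi)^2.
\end{align*}
We sum over the four fields. By Lemma \ref{lem:frames}-(i), the second line contributes $-(|x|^2+s^2)\kappa$.

The field $\xi_0^\sigma$ has dilation coefficient $\lambda$ and $w=0$. For $j\geq1$, the field $\xi_j^\sigma$ has dilation coefficient $0$ and $w=\lambda e_j$. The identities
$$
(e_j\times x)\times(e_j\times\dot x)=\big(e_j\cdot(x\times\dot x)\big)e_j,\qquad\sum_{j=1}^3e_j\times(e_j\times\dot x)=-2\dot x
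$$
give $\sum_{j=0}^3\xi_j^\sigma\times\dot\xi_j^\sigma=2x\times\dot x-2s\dot x$. So the first line contributes
$$
2|\dot x|^2-2\lambda\nabla U\cdot x-4b\cdot(x\times\dot x)+4s\,b\cdot\dot x.
$$
By \eqref{eq:motion}, $\ddot x=2b\times\dot x-\lambda\nabla U$. Hence the first three of these terms add up to $\frac d{dt}(2x\cdot\dot x)$.
\end{proof}

\subsection{End of the proof}

Assume the trace condition on an open set $\mathcal O$ containing the projection of $P$. On $\mathcal O\cap\mathcal H_E$, away from the centers, set
$$
\psi:=\frac{\mathcal K_E}{1+(\Delta U)^2}>0,\qquad\theta:=\frac1{r^2+\psi}.
$$
Thus $\theta$ is smooth also where the speed vanishes. Since $\theta r^2\leq1$ and $|\psi\Delta U|\leq\mathcal K_E/2$, we obtain
$$
\kappa\geq\Delta U+\theta|\nabla U|^2=\theta(\mathcal K_E+\psi\Delta U)>0.
$$

Choose $z_0\in P\cap\dot\Sigma_E$ with $\dot q\neq0$. Choose a ball $\mathcal B$ around it whose closure projects into $\mathcal O\cap\{U<E\}$, away from the centers. Let $P_n=(p_n,q_n)$ be given by Proposition \ref{prop:approx}. For $n$ large, $q_n$ lies in $\mathcal O\cap\mathcal H_E$ and avoids the centers. Evaluating vector fields along $q_n$ defines a quadratic form $B_n(\xi):=Q_n(\xi,\tau_\xi)$ on $\mathcal V$.

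Outside $\mathcal B$, the curve $q_n$ solves \eqref{eq:motion} with energy $E$, so \eqref{eq:identity} holds exactly. Inside $\mathcal B$, the difference between the two sides of \eqref{eq:identity} is a continuous function of the point, of $\sigma$, and of the $2$-jet of $\phi_n$, and it vanishes when this jet does. It therefore tends to $0$, uniformly for $|\sigma|=1$. The periods are bounded and the total derivative integrates to zero, so
\begin{equation}\label{eq:sum}
\sum_{j=0}^3B_n(\xi_j^\sigma)=-\int_0^{T(P_n)}\big(|\lambda q_n-c|^2+s^2\big)\kappa(q_n)\,dt+o(1),
\end{equation}
uniformly for $|\sigma|=1$.

The integrand is non-negative. For a fixed small $t_0>0$, its integral over $[0,t_0]$ converges to the corresponding integral along $P$. The latter is a positive definite quadratic form in $\sigma$, because $q$ is non-constant on $[0,t_0]$ and $\kappa>0$ there. Hence \eqref{eq:sum} is negative for every unit $\sigma$ when $n$ is large. By Lemma \ref{lem:frames}-(ii), $B_n$ is negative definite on a plane. Propositions \ref{prop:index} and \ref{prop:approx} give $\CZ(P)=\CZ(P_n)\geq2$. This proves Theorem \ref{thm:abstract}. \qed

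\begin{rem}
The proof only needs $\kappa\geq0$ on $\mathcal O\cap\mathcal H_E$ and $\kappa>0$ at the position of $z_0$. If $b=0$ and $\Delta U\geq0$, take $\theta=1/(r^2+1)$ and choose $z_0$ with $\dot q\neq0$ and $\nabla U\neq0$. It follows that every periodic orbit of the spatial problem of $l$ fixed centers has index at least $2$, for all masses, positions, and energies.
\end{rem}

\section{The spatial circular restricted three-body problem}\label{sec:3bp}

Let $U$ be given by \eqref{eq:U}. Then $\Delta U=-2$, and
\begin{equation}\label{eq:K}
\mathcal K_E=|\nabla U|^2-4(E-U).
\end{equation}
A rotation by $\pi$ about the $q_3$-axis interchanges the primaries and replaces $\mu$ with $1-\mu$. We may thus work around the earth.

Write $q=-\mu e_1+\rho n$, with $|n|=1$ and $0<\rho<1$, and let $u(\rho):=U(-\mu e_1+\rho e_1)$ be the potential on the segment between the primaries. Explicitly,
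\begin{equation}\label{eq:u}
u(\rho)=-\frac{1-\mu}\rho-\frac{\rho^2}2-\frac{\mu\rho^2}{1-\rho}-\mu-\frac{\mu^2}2,
\end{equation}
and
\begin{equation}\label{eq:g}
u''=-1-2g,\qquad g(\rho):=\frac{1-\mu}{\rho^3}+\frac\mu{(1-\rho)^3}>1.
\end{equation}
The function $u$ has a unique critical point $\rho_1$, the distance from the earth to $\hat l_1$. We have $u(\rho_1)=L_1:=L_1(\mu)$ and $u'>0$ on $(0,\rho_1)$. Let $B^e$ and $B^m$ be the closed balls centered at the earth and the moon whose boundaries pass through $\hat l_1$.

\begin{prop}\label{prop:gradient}
The following statements hold:
\begin{itemize}
\item[(i)] $U\geq u(\rho)$ and $\partial_\rho U\geq u'(\rho)$ for all $0<\rho<1$ and all $n$.
\item[(ii)] $U>L_1$ on $(\partial B^e\cup\partial B^m)\setminus\{\hat l_1\}$.
\item[(iii)] $|\nabla U|^2\geq6(L_1-U)$ on $B^e\cup B^m$, away from the primaries.
\end{itemize}
\end{prop}

\begin{proof}
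Expand the potential of the moon in Legendre polynomials $\mathsf P_k$. The term of degree one cancels against the centrifugal potential, and we obtain
$$
U(q)-u(\rho)=\frac12n_3^2\rho^2+\mu\sum_{k\geq2}\big(1-\mathsf P_k(n_1)\big)\rho^k.
$$
Since $|\mathsf P_k|\leq1$ on $[-1,1]$, this power series has non-negative coefficients, which proves (i). Its cubic coefficient is positive unless $n=e_1$, which proves (ii). Finally, $u''<-3$ by \eqref{eq:g}. Hence, for $0<\rho\leq\rho_1$,
$$
|\nabla U|^2\geq u'(\rho)^2=-2\int_\rho^{\rho_1}u'u''\geq6\int_\rho^{\rho_1}u'=6(L_1-u(\rho))\geq6(L_1-U).
$$
This is (iii).
\end{proof}

Combining \eqref{eq:K} with Proposition \ref{prop:gradient}-(iii), we find
\begin{equation}\label{eq:Kbound}
\mathcal K_E\geq\frac13|\nabla U|^2+4(L_1-E)\quad\text{on }B^e\cup B^m.
\end{equation}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Energies below the first Lagrange value}

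Let $E<L_1$. By Proposition \ref{prop:gradient}-(ii), $\M^e_{\mu,E}$ and $\M^m_{\mu,E}$ project into the interiors of $B^e$ and $B^m$. The trace condition holds there by \eqref{eq:Kbound}, and Theorem \ref{thm:abstract} gives (i).

\subsection{Orbits entering the neck}

For $E\geq L_1$, the trace condition fails at $\hat l_1$. As in \cite[Theorem 1.8]{LS1}, we use that an orbit passing near the equilibrium stays near it for a long time. With $g_1:=g(\rho_1)>1$, we have
\begin{equation}\label{eq:hess}
\nabla^2U(\hat l_1)=\mathrm{diag}(-1-2g_1,\ g_1-1,\ g_1).
\end{equation}

\begin{lem}\label{lem:neck}
There exist $\epsilon>0$ and a closed ball $\mathcal N$ centered at $\hat l_1$ such that every periodic orbit $P$ with energy at most $L_1+\epsilon$ whose projection meets $\mathcal N$ has $\CZ(P)\geq2$.
\end{lem}

\begin{proof}
By \eqref{eq:hess}, there exist $\nu>0$ and a closed ball $\mathcal N_0$ around $\hat l_1$, not containing the primaries, on which $\nabla^2U(a,a)\geq2\nu^2|a|^2$ for all $a\perp e_1$. If $\mathcal N$ and $\epsilon$ are small, a solution with $q(0)\in\mathcal N$ and energy at most $L_1+\epsilon$ has small initial speed. It thus starts close to $l_1$, and we may assume that $q(t)\in\mathcal N_0$ for $0\leq t\leq\pi/\nu$.

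Let $P$ be such a periodic solution. If $T(P)\leq\pi/\nu$, then $P$ projects into $\mathcal N_0$, and we set $\chi\equiv1$. Otherwise, we set $\chi(t)=\sin\nu t$ on $[0,\pi/\nu]$ and $\chi=0$ on the rest of the period. In both cases, \eqref{eq:Q} gives
$$
\int\mathcal Q(\chi a,0)\,dt\leq|a|^2\int(\dot\chi^2-2\nu^2\chi^2)\,dt<0,\qquad\forall\,0\neq a\perp e_1.
$$
Apply Proposition \ref{prop:approx} with $z_0=P(0)$. There are no collisions on the support of $\chi$, and the periods converge. Hence $a\mapsto Q_n(\chi a,0)$ is negative definite on $e_1^\perp$ for $n$ large. Proposition \ref{prop:index} completes the proof.
\end{proof}

We now prove (ii). Let $\delta$ be the radius of $\mathcal N$. At points of $\partial\mathcal N$ outside the interiors of $B^e$ and $B^m$, the first coordinate of $q-\hat l_1$ is $O(\delta^2)$. After shrinking $\delta$, \eqref{eq:hess} gives $U>L_1$ at these points. By Proposition \ref{prop:gradient}-(ii), the same inequality holds on $(\partial B^e\cup\partial B^m)\setminus\mathrm{int}\,\mathcal N$. Both sets are compact, so we may shrink $\epsilon$ until $U>L_1+\epsilon$ on them. Then, for $E<L_1+\epsilon$, the set $\M_{\mu,E}$ projects into $\mathcal N\cup\mathcal O$, where
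$$
\mathcal O:=(\mathrm{int}\,B^e\cup\mathrm{int}\,B^m)\setminus\mathcal N.
$$

The set $\mathcal O\cap\mathcal H_{L_1+\epsilon}$ stays away from $\partial B^e\cup\partial B^m$. By Proposition \ref{prop:gradient}-(i), there exists $c_0>0$ with $|\nabla U|\geq c_0$ on it. Shrink $\epsilon$ again so that $12\epsilon<c_0^2$. Then \eqref{eq:Kbound} gives the trace condition on $\mathcal O$ for all $E<L_1+\epsilon$. The projection of a periodic orbit in $\M_{\mu,E}$ either meets $\mathcal N$ or lies in $\mathcal O$. Lemma \ref{lem:neck} applies in the first case and Theorem \ref{thm:abstract} in the second. This proves (ii).

\subsection{Growth of the index}

Let $E\leq L_1$. Away from collisions, Proposition \ref{prop:gradient} gives $\nabla U\neq0$ and $3|\dot q|^2\leq|\nabla U|^2$ on $\M_{\mu,E}$. For a function $\chi(t)$, set $\tau_j:=3\chi\,\partial_jU/|\nabla U|^2$. From \eqref{eq:Q} and $\Delta U=-2$, we obtain
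\begin{align*}
\sum_{j=1}^3\mathcal Q(\chi e_j,\tau_j)&=3\dot\chi^2-6\chi\dot\chi\,\frac{\nabla U\cdot\dot q}{|\nabla U|^2}+\Big(\frac{9|\dot q|^2}{|\nabla U|^2}+2-6\Big)\chi^2\\
&\leq3\dot\chi^2+2\sqrt3\,|\chi\dot\chi|-\chi^2\leq9\dot\chi^2-\frac12\chi^2.
\end{align*}
If $\chi$ is one arch of a sine function on an interval of length $27/2>3\sqrt2\,\pi$, the integral of the right-hand side is a negative constant.

Let $k:=\lfloor T(P)/14\rfloor$, and take $P_n$ as in Proposition \ref{prop:approx}. The inequality above holds along $P_n$ outside $\mathcal B$, and holds up to a uniform error $o(1)$ inside $\mathcal B$. For $n$ large, one period of $P_n$ contains $k$ disjoint intervals of length $27/2$. Each of them supports a pair $(\chi e_j,\tau_j)$ on which $Q_n$ is negative. Pairs with disjoint supports are $Q_n$-orthogonal, so Proposition \ref{prop:index} gives (iii).

\subsection{Hill's problem}

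Here again $\Delta U=-2$. Write $q=\rho n$ and $u(\rho):=-3/\rho-\frac32\rho^2$. Then
$$
U-u=\Big(\frac32(1-n_1^2)+\frac12n_3^2\Big)\rho^2,\qquad u''<-3,\qquad u'(1)=0,\qquad u(1)=-\frac92.
$$
Hence, for $E<-9/2$, the bounded component projects into the open unit ball. The proof of Proposition \ref{prop:gradient}-(iii) gives $|\nabla U|^2\geq6(-\frac92-U)$ on this ball, and the proofs of (i) and (iii) apply unchanged. This finishes the proof of Theorem \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:planar}}

Identify the plane $q_3=0$ with $\C$, and fix $E<L_1$. It suffices to treat the component around the earth. In Levi-Civita coordinates $q+\mu=z^2$, $p-i\mu=y/(2\bar z)$, the regularized Hamiltonian is
$$
K:=4|z|^2(H-E)=\frac12|y+F(z)|^2+V(z),\qquad F:=2i|z|^2z,\qquad V:=4|z|^2(U-E).
$$
It is smooth for $|z|<1$. The component of $K^{-1}(0)$ over $\{|z|^2<\rho_1\}$ is a three-sphere double covering the regularized component. Contractible periodic orbits lift to periodic orbits of $K$ with the same index. They satisfy
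\begin{equation}\label{eq:LC}
\ddot z=8|z|^2i\dot z-\nabla V,\qquad|\dot z|=R:=\sqrt{-2V}.
\end{equation}
In this section, all Laplacians are two-dimensional, and $\rho=|z|^2$.

\begin{lem}\label{lem:planar}
We have $R^2(\Delta V-16|z|R)+|\nabla V|^2>0$ on $\{V\leq0,\ \rho<\rho_1\}$.
\end{lem}

\begin{proof}
Where $R=0$, we have $\partial_\rho V=4\rho\,\partial_\rho U>0$, and the claim holds. Assume that $R>0$, and let $G:=\Delta V+|\nabla V|^2/R^2-16|z|R$. For $\rho>0$, we use $\Delta_z=4\rho\Delta_q$ and $R=2\sqrt\rho\,r$, and keep only the radial part of $\nabla V$. This gives
\begin{equation}\label{eq:G}
\frac G{16\rho^2}\geq\Delta_qU+\frac{\partial_\rho U}\rho+\frac{(\partial_\rho U)^2}{r^2}-\frac{r^2}{4\rho^2}-\frac{2r}\rho,
\end{equation}
with equality for radial potentials.

By Proposition \ref{prop:gradient}-(i), $\partial_\rho U\geq u'>0$ and $r\leq r_0:=\sqrt{2(L_1-u)}$. The distance to the moon is at least $1-\rho$, and \eqref{eq:u} gives $u'/\rho\leq g-1$. Hence
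$$
\Delta_qU\geq-2-g\geq u''+u'/\rho.
$$
So the right-hand side of \eqref{eq:G} does not increase when $(U,E)$ is replaced with $(u,L_1)$. With $S(\rho):=\sqrt\rho\,r_0$ and $R_0:=2S$, this means that
\begin{equation}\label{eq:G0}
G\geq-R_0\big(\Delta_zR_0+16|z|\big)=-16S\big(\rho S''+S'+2\sqrt\rho\big).
\end{equation}
By continuity, \eqref{eq:G0} also holds at $\rho=0$.

By \eqref{eq:u}, $S^2$ differs from $\rho^3+2\mu\big((1-\rho)^{-1}-\rho^2\big)$ by an affine function. It has a double zero at $\rho_1$. Therefore,
$$
S=(\rho_1-\rho)\sqrt h,\qquad h:=\rho+2\rho_1+2\mu\Big(\frac1{(1-\rho_1)^2(1-\rho)}-1\Big).
$$
Define $\Lambda f:=f+(3\rho-\rho_1)f'-\rho(\rho_1-\rho)f''$. Since $(\sqrt h)''\leq h''/(2\sqrt h)$, we have
$$
\rho S''+S'\leq-\frac{h+\Lambda h}{2\sqrt h}.
$$
Now $\Lambda1=1$ and $\Lambda(\rho+2\rho_1)=4\rho+\rho_1$. Using $\rho_1-\rho<1-\rho$, we also find
$$
\Lambda\Big(\frac1{1-\rho}\Big)\geq\frac{(1-\rho)+(3\rho-\rho_1)-2\rho}{(1-\rho)^2}=\frac{1-\rho_1}{(1-\rho)^2}\geq(1-\rho_1)^2.
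$$
Thus $\Lambda h>4\rho$, and $\rho S''+S'<-(h+4\rho)/(2\sqrt h)\leq-2\sqrt\rho$. By \eqref{eq:G0}, $G>0$.
\end{proof}

The set in Lemma \ref{lem:planar} is compact. Hence, for a small constant $\psi>0$ and $\theta:=1/(R^2+\psi)$, the function
$$
\kappa:=16\,iz\cdot\dot z+\Delta V+(2\theta-\theta^2R^2)|\nabla V|^2\geq\Delta V-16|z|R+\theta|\nabla V|^2
$$
is positive on the three-sphere.

Let $\mathcal V'$ be the real vector space of fields $\xi=\alpha z+\beta$, with $\alpha,\beta\in\C$, and set $\tau_\xi:=\mathrm{Re}\,\alpha+\theta\nabla V\cdot\xi$. For $(\lambda,c)\in\R\times\C$, let $x:=\lambda z-c$. We have
$$
(DF\,x)\cdot\dot x+(DF\,ix)\cdot i\dot x=8|z|^2\,ix\cdot\dot x,\qquad\Delta F=16iz.
$$
Computing as in Proposition \ref{prop:identity}, now with \eqref{eq:QF} and \eqref{eq:LC}, we obtain
\begin{align*}
\mathcal Q(x,\tau_x)+\mathcal Q(ix,\tau_{ix})&=|\dot x|^2-2\lambda\nabla V\cdot x-16|z|^2\,ix\cdot\dot x-|x|^2\kappa\\
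&=\frac d{dt}(2x\cdot\dot x)-|\dot x|^2-|x|^2\kappa.
\end{align*}
Along a periodic orbit $P$ of $K$, the integral of this expression is negative whenever $(\lambda,c)\neq0$.

Given a real linear functional $\ell$ on $\mathcal V'$, the two equations $\ell(x)=\ell(ix)=0$ have a non-zero solution $(\lambda,c)\in\R\times\C$. So $\xi\mapsto Q(\xi,\tau_\xi)$ takes a negative value on every hyperplane of $\mathcal V'$, and is therefore negative definite on a plane. This persists under the perturbation in Proposition \ref{prop:approx}, and Proposition \ref{prop:index} gives $\CZ(P)\geq2$. The proof of Theorem \ref{thm:planar} is complete. \qed

\end{document}
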